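\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\tX}{\widetilde X}\newcommand{\ep}{\varepsilon}
\newcommand{\lsw}{\lambda_{\rm SW}}\newcommand{\lfo}{\lambda_{\rm FO}}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\sign}{sign}
\newtheorem{thh}{Theorem}[chapter]
\newtheorem{prop}[thh]{Proposition}\newtheorem{lemma}[thh]{Lemma}\newtheorem{coro}[thh]{Corollary}
\theoremstyle{definition}\newtheorem{de}[thh]{Definition}

\title{Seiberg--Witten theory with periodic ends\\ and the Furuta--Ohta invariant}
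\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\chapter*{Abstract}

Let $X$ be a smooth 4-manifold with the $\Z[\Z]$-homology of $S^1\times S^3$. Mrowka, Ruberman and Saveliev defined an integer $\lsw(X)$ by counting Seiberg--Witten monopoles on $X$ and correcting the count by a Dirac index on a manifold with a periodic end. They conjectured that $\lsw(X)=-\lfo(X)$, where $\lfo$ is the Furuta--Ohta count of flat $SU(2)$ connections. We prove this conjecture.

First we describe the ends of three moduli spaces of charge one on $X$: those of $SU(2)$ instantons, $SU(3)$ instantons and $SU(2)$ monopoles. Next we cut a compact 4-manifold out of the first space. The other two spaces identify two of its relative Chern numbers with the counts of flat connections and of monopoles. Finally we show that a linear combination of these Chern numbers gives the end-periodic correction term.

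It follows that $\lfo$ reduces modulo 2 to the Rohlin invariant.

\medskip\noindent Keywords: 4-manifold, periodic end, Seiberg--Witten theory, instanton, Casson invariant.

\medskip\noindent AMS classification: 57R57, 57K41, 58D27, 58J20.

\chapter{Introduction}

\section{Two invariants of a homology $S^1\times S^3$}

Throughout, $X$ is a closed oriented smooth 4-manifold such that
$$H_*(X;\Z)\cong H_*(S^1\times S^3;\Z),\qquad H_*(\tX;\Z)\cong H_*(S^3;\Z),$$
where $\tX$ is the infinite cyclic cover. Fix a spin structure and a generator $\theta$ of $H^1(X;\Z)$. Represent $\theta$ by a map $\tau:X\to\R/\Z$ for which $Y=\tau^{-1}(0)$ is a connected regular fibre, and denote its lift $\tX\to\R$ by $\tau$ too. Choose a compact simply connected spin manifold $V$ with $\partial V=Y$. Then
$$Q:=V\cup_Y\{\tau\ge0\}$$
is a spin manifold with one periodic end.

For a metric $g$ and an imaginary 1-form $\beta$ on $X$, let $D=D^++\beta$ be the perturbed Dirac operator, and $\M(X,g,\beta)$ the Seiberg--Witten moduli space with perturbation $d^+\beta$. A generic pair $(g,\beta)$ is \emph{regular}: the moduli space consists of finitely many nondegenerate irreducible points, and $D$ is invertible after twisting by any flat unitary line bundle. We fix such a pair. Then $D$ is Fredholm on $Q$, and one puts
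$$w(X,g,\beta):=\ind_\C(D;Q)+\tfrac18\sign V,\qquad \lsw(X):=\#\M(X,g,\beta)-w(X,g,\beta).$$
By \cite[Theorem A]{MRS}, the integer $\lsw(X)$ does not depend on $(g,\beta)$, and modulo 2 it is the Rohlin invariant $\rho(X)=\frac18\sign V$.

The irreducible flat $SU(2)$ connections on $X$ form a compact moduli space, cut out by the index zero equation $F_A^+=0$. The invariant $\lfo(X)$ is one quarter of the signed number of irreducible solutions after a small generic perturbation \cite{FO,RS}. For $X=S^1\times\Sigma$ it is the Casson invariant of $\Sigma$.

\section{Periodic ends and the comparison problem}

Gauge theory on manifolds with periodic ends goes back to Taubes \cite{T1}. Our starting point is Veloso's thesis \cite{V}, which sets up the Seiberg--Witten equations on such manifolds when the ends have non-negative scalar curvature. Lin \cite{Lin} and Konno--Taniguchi \cite{KT} used equations of this kind to obstruct metrics of positive scalar curvature. The invariant $\lsw$ needs no curvature assumption, but its definition gives no link with the fundamental group. Such a link was proposed in \cite[Conjecture B]{MRS}, as an analogue for $b^+=0$ of Witten's relation between Donaldson and Seiberg--Witten invariants.

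\medskip\noindent{\bf Question:} \emph{Is $\lsw(X)=-\lfo(X)$ for every $X$ as above?}\medskip

For products this follows from Lim's theorem \cite{Lim}, see \cite{MRS}. Further examples were checked in \cite{MRS}, and Lin, Ruberman and Saveliev treated a class of finite order mapping tori \cite{LRS2}, using their splitting formula \cite{LRS1}. Ma proved a torus surgery formula for $\lsw$ \cite{Ma}. These verifications compute the two sides separately.

The idea of comparing the two theories through non-abelian monopoles is due to Pidstrigach--Tyurin \cite{PT} and Okonek--Teleman \cite{OT}. It was developed by Feehan--Leness, who studied in particular Seiberg--Witten solutions with one bubble \cite{FL1,FL2}. We use their cobordism in charge one. It relates $\#\M$ to instantons of charge one, rather than to flat connections. The new ingredients are a second cobordism, made of $SU(3)$ instantons, and an index identity which connects the two.

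\section{The results}

\begin{thh}\label{main}
Let $X$ be a closed, oriented and homology oriented smooth 4-manifold with the $\Z[\Z]$-homology of $S^1\times S^3$. Then
$$\lsw(X)=-\lfo(X).$$
\end{thh}

The first consequence below is the main conjecture of the survey \cite{RS}.

\begin{coro}\label{cor}
\begin{enumerate}
\item $\lfo(X)\equiv\rho(X)\pmod 2$.
\item If $\pi_1(X)$ has no irreducible $SU(2)$ representation, for instance if $X$ is a homotopy $S^1\times S^3$, then $\lsw(X)=0$, and hence $\rho(X)=0$.
\item If $X$ has a metric of positive scalar curvature and $Y$ is a rational homology sphere, then $\lfo(X)$ is the monopole Fr\o yshov invariant $h(Y)$ of the induced spin structure.
\end{enumerate}
\end{coro}

Call a constant \emph{universal} if it depends neither on $(X,g,\beta)$ nor on any choice made below. We construct a compact oriented 4-manifold $N$ with boundary, whose points are perturbed $SU(2)$ instantons of charge one. Coupling $D$ and $P=(d^*,d^+)$ to these instantons gives two relative Chern numbers, $n_D(N)$ and $n_P(N)$. We prove three identities with universal rational coefficients:
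\begin{align}
n_D(N)&=C_1\,\#\M(X,g,\beta),\label{one}\\
n_P(N)&=C_2\,\lfo(X),\label{two}\\
n_P(N)-4n_D(N)&=-4w(X,g,\beta)+C_3\,\lfo(X)+C_4.\label{three}
\end{align}
The first comes from monopoles, since $D$ is the normal operator of the instantons among the monopoles. The second comes from $SU(3)$, since $P$ is the normal operator of the $SU(2)$ instantons among the $SU(3)$ instantons. Irreducible flat $SU(3)$ connections do not contribute to it. The third is a statement in linear index theory. Three examples then determine the constants that matter.

Chapter \ref{ch:per} treats the periodic end. Chapters \ref{ch:pert} and \ref{ch:glue} contain the nonlinear analysis. We prove the gluing theorem that we need, and assume no gluing hypothesis for monopoles. Identities \eqref{one} and \eqref{two} are proved in Chapter \ref{ch:cob}, identity \eqref{three} in Chapter \ref{ch:ind}, and the theorem in Chapter \ref{ch:end}. A linear patching lemma is placed in the Appendix.

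Cohomology has rational or real coefficients unless indicated. Universal bundles may exist only up to the finite centre of the structure group. This affects neither their rational characteristic classes nor the rational families index theorem \cite{AS}.

\chapter{Operators on the periodic end}\label{ch:per}

In this chapter we replace $P$, which is not Fredholm on $Q$, by a nearby operator which is, and we compute its index.

\section{Twisted cohomology}

Put $d_s=d-s\,d\tau\wedge$ and $P^s=(d_s^*,d_s^+):\Omega^1\to\Omega^0\oplus\Omega^+$.

\begin{lemma}\label{inv}
For small $s>0$, the operator $P^s$ is invertible on $X$ after twisting by any flat unitary line bundle. Hence $P^s$, like $D$, is invertible on $\tX$ and Fredholm on $Q$.
\end{lemma}
\begin{proof}
Milnor's exact sequence for $\tX\to X$ gives $H^*(X;\C_\xi)=0$ for $\xi\in\C^*\setminus\{1\}$. Also $H^2(X;\C)=0$. So the twisted $d^+$ is onto for all $\xi\in S^1$, and $d_s^+$ is onto for small $s$. The twisted $d_s$ is injective on functions when $s\ne0$. The complex has Euler characteristic zero, so it is exact. The last statement is Taubes's Fourier--Laplace criterion \cite[\S4]{T1}.
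\end{proof}

\section{The index on $Q$}

\begin{lemma}\label{indQ}
One has $H^j_c(Q)=0$ for $j\neq2,4$. The intersection form on $H^2_c(Q)$ is nondegenerate, of finite rank $b_2(Q)$ and signature $\sign V$. For small $s>0$, $\ind(P^s;Q)=-b^+(Q)$.
\end{lemma}
\begin{proof}
By Mayer--Vietoris, $H_1(Y)$ surjects onto $H_1(\{\tau\ge0\})$, so $H_1(Q)=0$. As $Q$ has one end, the first statement follows. Both $H^j(\tX)$ and $H_c^{j+1}(\tX)$ vanish for $j=1,2$, so the end has no cohomology in these degrees. Thus $H^2_c(Q)\cong H^2(Q)=H^2_c(Q)^*$, which gives nondegeneracy and finite rank. The signature is given by Novikov additivity.

The $L^2$ complex of $d_s$ is isomorphic to the complex of $d$ on $e^{-s\tau}L^2$, whose elements we call decaying. On $\tX$ this weighted de Rham complex is exact, by the Fourier--Laplace transform. A closed decaying form of degree 1 or 2 on the end extends, from a smaller end, to a closed form on $\tX$ vanishing for $\tau\ll0$, because $H^2_c(\tX)=H^3_c(\tX)=0$. It therefore has a decaying primitive. So the decaying cohomology of $Q$ is $H^*_c(Q)$ in degrees $\le2$.

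By Stokes, a decaying 1-form with $d^+a=0$ is closed. Hence the complex $\Omega^0\to\Omega^1\to\Omega^+$ has no cohomology in degrees $0$ and $1$. The cokernel $\mathbb H^\pm$ of $d^\pm$ consists of closed (anti-)self-dual forms in $e^{s\tau}L^2$. These forms decay, because the kernel of $\Delta_\pm$ is independent of the weight near zero \cite[\S\S2.3--2.4]{V}. The hypotheses used there are $b^\pm(X)=0$, $b_1(X)=1$ and $H^1(X;\C_\xi)=0$ for $\xi\in S^1\setminus\{1\}$.

For a closed decaying 2-form $\eta$, write $\eta^+=h+d^+a$ with $h\in\mathbb H^+$. Then $\eta-h-da\in\mathbb H^-$. By Stokes, no nonzero element of $\mathbb H^+\oplus\mathbb H^-$ has a decaying primitive. So $H^2_c(Q)=\mathbb H^+\oplus\mathbb H^-$, and $\dim\mathbb H^+=b^+(Q)$.
\end{proof}

\chapter{Perturbations and compactness}\label{ch:pert}

We introduce three equations and perturb them compatibly, so that the solutions of charge zero become regular and remain the only possible limits under bubbling.

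\section{The three equations}

Let $E\to X$ have structure group $G=SU(n)$ and charge $c_2(E)=m$. Consider
\begin{align*}
({\rm I}_n)&\qquad F_A^+=0,&& n=2,3,\\
({\rm M})&\qquad F_A^+=(\phi\otimes\phi^*)_{00},\quad D_A\phi=0,&& n=2,\ \phi\in\Gamma(S^+\otimes E).
\end{align*}
Here $00$ denotes the part which is trace-free in both factors. Configurations $c=(A,\phi)$ are of class $L^6_1$, with $\phi$ absent in $({\rm I}_n)$. The expected dimensions modulo gauge are $8m$, $12m$ and $6m$. In (M) a circle acts by multiplication on $\phi$, and we include it among the symmetries. A solution is \emph{regular} if the linearized equation is onto.

A configuration is \emph{free} if its stabilizer is the finite central group which acts trivially everywhere. The other configurations are:
\begin{itemize}
\item abelian connections with $\phi=0$;
\item in $({\rm I}_3)$, sums $E'\oplus L$ with $E'$ irreducible of rank two;
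\item in (M), irreducible connections with $\phi=0$;
\item in (M), sums $L\oplus L^{-1}$ with $0\ne\phi\in\Gamma(S^+\otimes L)$.
\end{itemize}
In the last three cases the stabilizer is, up to that finite group, a circle. It acts on the normal directions with a single weight, so the normal part of the linearization is a complex operator. In the last case (M) is the Seiberg--Witten equation, after rescaling $\phi$, and the solutions form $\M(X,g,\beta)$.

Abelian flat connections, framed at a point, form a copy of $G$. They are regular in all three problems, since $H^2(X;\C_\xi)=0$ and $(g,\beta)$ is regular. They are therefore isolated from the other solutions.

\section{The perturbed equations}

We use a variant of the holonomy perturbations of \cite{D2,K}. An \emph{observable} of $c$ at $x$ is one of the following:
\begin{itemize}
\item the holonomy around an immersed loop based at $x$;
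\item the integral over such a loop of the pairing of $\phi$ with a given test spinor, transported back to $E_x$.
\end{itemize}
The observables at $x$ determine $c$ up to gauge transformations equal to $1$ at $x$. The same holds for tangent vectors.

Fix $x_0\in Y$. Take a ball $B$ and finitely many smooth families of loops $q_j(x,\cdot)$ based at $x\in\bar B$. We require that they miss $x_0$ and that each $q_j(\cdot,t)$ be a local diffeomorphism. They give a tuple of observables $o_x(c)$. A basic perturbation is the section
$$x\longmapsto\Psi(x,o_x(c))\in(\Lambda^+\otimes\mathfrak{su}(E))_x\oplus(S^-\otimes E)_x,$$
where $\Psi$ is smooth, equivariant and compactly supported. We add to the equations a finite sum of these, multiplied by
$$\chi(c)=\chi_0\Big(\|\phi\|^2_{L^2}+\int_{B_0}\sum_{i,j}\big|[h_i,h_j]-1\big|^2\Big).$$
Here the $h_i$ are the holonomies of one such system of loops which generates $\pi_1(X)$. The function $\chi_0$ vanishes near $0$ and equals $1$ outside a slightly larger interval. The resulting term is bounded in $L^\infty$, and it is a smooth map $L^6_1\to L^6$ with compact derivative.

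\section{A convergence lemma}

\begin{lemma}\label{uhl}
Let the perturbations range over a compact subset of a finite dimensional space. Then $|\phi|$ and $|F^+_A|$ are uniformly bounded on solutions, and their charges are bounded below. A sequence of solutions of charge $m$ subconverges modulo gauge, in $L^6_{1,\rm loc}$ off a finite set, to a solution of charge $m'\le m$. The difference $m-m'$ is the total charge of the ASD bubbles.
\end{lemma}
\begin{proof}
We have $|D^+_A\phi|\le C(1+|\phi|)$ and $\langle(\phi\otimes\phi^*)_{00}\phi,\phi\rangle\ge C^{-1}|\phi|^4$ \cite{FL1}. Pairing the Weitzenb\"ock formula with $\phi$ bounds $\|\phi\|_{L^4}$. Pairing it with $|\phi|^{2q}\phi$ and using Moser iteration bounds $\sup|\phi|$. So $F_A^+$ is bounded, and the Chern--Weil formula bounds the charge below and, for fixed charge, the energy above.

Uhlenbeck's compactness and removable singularity theorems hold for connections with bounded $F^+$ \cite[\S3]{K}. They give weak $L^6_{1,\rm loc}$ convergence, and the rescaled limits are ASD. For almost every $x$, the loops $q_j(x,\cdot)$ miss the bubble points. By dominated convergence, the perturbation terms converge in $L^6$ to those of the limit. Thus the limit is a solution, and elliptic estimates make the convergence strong.
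\end{proof}

In particular, the argument of $\chi_0$ is bounded away from zero on the unperturbed solutions of charge $\le0$ which are not abelian flat. We choose $\chi_0$ so that $\chi=1$ near all of these.

\section{Solutions of charge at most zero}

\begin{prop}\label{zero}
There are arbitrarily small perturbations with the following properties.
\begin{enumerate}
\item In every charge, {\rm(M)} with $\phi=0$ is $({\rm I}_2)$. A sum $E'\oplus L$ solves $({\rm I}_3)$ if and only if $L$ is flat and $E'\otimes L^{1/2}$ solves $({\rm I}_2)$.
\item There is no solution of negative charge, and all solutions of charge zero are regular.
\item Besides the abelian flat connections, the solutions of charge zero are:
\begin{itemize}
\item for $({\rm I}_2)$, a finite set $\cR$ with signed count $4\lfo(X)$;
\item for {\rm(M)}, the sets $\cR$ and $\M(X,g,\beta)$;
\item for $({\rm I}_3)$, finitely many free points and finitely many circles of sums $E'\oplus L$. The holonomy $z$ of $L^{-1}$ makes the union of these circles a covering of $S^1$, with fibre $\cR$ over $1$.
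\end{itemize}
\end{enumerate}
\end{prop}
\begin{proof}
Let $c$ be a solution and $x\ne x_0$. Some finite tuple of observables at $x$ has the same stabilizer as $c$. If $c$ is free, $\Psi$ can take arbitrary values near $x$, so the perturbations span a dense subspace of the target.

Suppose the stabilizer is a circle, and let $v$ be a normal vector which is not tangent to the gauge orbit. For a large enough tuple, $do_x(v)$ is not tangent to the orbit of $o_x(c)$. There is only one weight. So we can find $\Psi$, vanishing on all non-free tuples, whose derivative along $do_x(v)$ is any given normal vector.

By Sard's theorem we can therefore achieve two things over a compact set of solutions. We can make the free solutions regular. We can also make transverse the space of pairs consisting of a non-free solution and a line in the kernel of its normal operator. Neither step changes the equation on non-free configurations.

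Start with $({\rm I}_2)$. Use only maps $\Psi$ which depend on the images of the holonomies in $SO(3)$, and are supported where these have trivial centralizer. This suffices: $\pi_1(\tX)$ is perfect, so an irreducible flat connection cannot have adjoint holonomy in $O(2)$. We obtain $\cR$. Use the same $\Psi$ in (M). For $({\rm I}_3)$, extend $\Psi$ first to tuples in $S(U(2)\times U(1))$, through the projection to $SO(3)$, and then by an equivariant tubular neighbourhood. This gives 1 and the circles in 3.

For small perturbations, Chern--Weil excludes instantons of negative charge. Monopoles of negative charge are free, because $H^2(X)=0$, and have negative expected dimension. We remove them one charge at a time, starting with the lowest, which is compact by Lemma \ref{uhl}. By the same lemma their absence is an open condition.

In charge zero the normal operators have index zero, and are parametrized by manifolds of dimension at most one. The space of kernel lines then has negative dimension, so they can be made invertible. The non-free solutions are now regular and isolated. The free ones form a compact set, and we make them regular too. In (M) they then form a 0-manifold with a free circle action, which is empty.
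\end{proof}

We fix these perturbations.

\chapter{Concentrated solutions}\label{ch:glue}

In this chapter we describe the ends of the moduli spaces of charge one. The method is that of Taubes and Donaldson \cite{T0,D1,DK}. The gauge condition is chosen so that the estimates are uniform near reducible backgrounds.

\section{Grafting}

Since $c_2(S^+)=0$, we can trivialize $S^+$ over $X$. Maps $X\to SU(2)$ can have any degree on $Y$, so we may suppose that the trivialization on $Y$ extends over $V$.

Let $I$ be the standard instanton on $T_xX$, framed at infinity by $S^+_x=\C^2\subset\C^n$. Its stabilizer $H$ is $\{\pm1\}$ for $n=2$, and $\{\diag(t,t,t^{-2})\}$ for $n=3$. Up to gauge, translation and dilation, $I$ is the only ASD connection of charge one on $\R^4$. It is regular, and its only infinitesimal deformations are these five \cite{AHS}.

Let $\cF_x$ be the compact manifold of gauge classes of charge zero solutions $\alpha$ with a frame $\iota:\C^n\to E_x$. Write $r$ for the distance to $x$. The \emph{graft} of $\alpha\in\cF_x$ at scale $\ep$ is defined as follows. In the radial gauge given by $\iota$, cut $\alpha$ off so that it is trivial for $r\le\sqrt\ep$. In this ball insert $I$, dilated to scale $\ep$ and cut off at $r\sim\sqrt\ep$. Up to gauge, the graft depends only on the class of $\alpha$ in $\cF_x/H$.

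A connection whose energy is concentrated like that of a small standard instanton has a \emph{centre} and a \emph{scale} \cite[\S III]{D1}. These are smooth gauge invariant functions. Locally they are determined by five equations $m_{x,\ep}(A)=0$, each prescribing the integral of $|F_A|^2$ against a test function of scale $\ep$. On $\R^4$ they return the five parameters of the instanton.

Let $\varrho=(r^2+\ep^2)^{1/2}$ near $x$, made constant outside a fixed ball. The metrics $\hat g=\varrho^{-2}g$ have uniformly bounded geometry. They consist of an inner region and an outer region, joined by a long, almost cylindrical neck. For a small $\delta>0$ put $\varpi=(\varrho+\ep/\varrho)^{-\delta}$ and
$$\|(a,\phi)\|_1=\|\varpi(a,\varrho\phi)\|_{L^6_1(\hat g)},\qquad\|(\eta,\psi)\|_0=\|\varpi(\eta,\varrho^2\psi)\|_{L^6(\hat g)}.$$
Derivatives are taken with the grafted connection, and spinors keep their original pointwise norm.

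Since $\varpi$ is bounded below, the quadratic terms of the equations are uniformly bounded in these norms. Along any compact family of immersed paths,
\begin{equation}\label{path}
\int\varpi^{-1}\varrho^{-1}\,ds\le C,\qquad\text{hence}\qquad\int(|a|_g+|\phi|)\,ds\le C\|(a,\phi)\|_1 .
\end{equation}
So observables and perturbations have uniformly bounded first and second derivatives. Grafts solve the equations up to an error with $\|\cdot\|_0=o(1)$ as $\ep\to0$.

\section{A decay lemma}

\begin{lemma}\label{decay}
Let $c_i$ be solutions of charge one with no convergent subsequence. Then their scales tend to zero. After gauge transformations, their $\|\cdot\|_1$-distance to the grafts with the same centre and scale tends to zero.
\end{lemma}
\begin{proof}
It suffices to treat a subsequence. By Lemma \ref{uhl} and Proposition \ref{zero}, the outer limit has charge zero and the inner limit is $I$. These account for all the energy.

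Let $J(t)$ be the energy on the part of the neck at $\hat g$-distance at least $t$ from both of its ends. It is small when $t$ and $i$ are large. It equals $2\|F^+\|^2=O(e^{-4t})$ plus two Chern--Simons boundary terms. In Uhlenbeck gauges each of these is bounded by a multiple of the nearby energy, and the integer ambiguity vanishes because all terms are small. Hence
$$J(t)\le C\big(J(t-1)-J(t+1)\big)+Ce^{-4t},$$
and $J(t)\le Ce^{-2\delta_1t}$ for a fixed $\delta_1\in(0,1)$.

The transition functions between consecutive Uhlenbeck gauges are within $Ce^{-\delta_1t}$ of constants. Patching gives a gauge on the neck in which the connection form has local $L^6_1$ norm $O(e^{-\delta_1t})$. The same bound holds for $\varrho\phi$, since $\phi$ is bounded. We take $\delta<\delta_1$. Then the part $t\ge t_0$ of the neck contributes $O(e^{-(\delta_1-\delta)t_0})$ to $\|\cdot\|_1$. In the limit, the neck gauge frames both the inner and the outer solution, and so determines $\alpha\in\cF_x$ up to $H$. On the rest of $X$ we have strong convergence for every $t_0$.
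\end{proof}

\section{The gluing theorem}

\begin{thh}\label{glue}
Consider $({\rm I}_3)$ or {\rm(M)}, and let $\ep$ be small. Each graft can be corrected by a term with $\|\cdot\|_1=o(1)$, continuously and equivariantly, to a configuration $c(x,\alpha)$ with centre $x$ and scale $\ep$, so that the following holds.
\begin{enumerate}
\item For $({\rm I}_3)$, $c$ is a bijection from $\bigcup_x\cF_x/H$ onto the solutions of scale $\ep$. These are regular, also when the centre and scale are prescribed. For each $x$, $c$ induces a diffeomorphism of framed spaces. On reducibles it preserves $z$.
\item For {\rm(M)}, $c(x,\alpha)$ solves the equations up to an error in a complex line $\Theta$, on which $H$ and the circle act by scalars. The resulting equivariant map $\cF_x\to\Theta$ is a Kuranishi model for all solutions with centre $x$ and scale $\ep$. If $\alpha$ has zero spinor, then so does $c(x,\alpha)$, and its normal operator is injective.
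\end{enumerate}
\end{thh}

The case of $({\rm I}_2)$ is the reducible part of 1 with $z=1$.

\begin{proof}
\emph{Step 1. Coordinates.} We work with configurations framed at $x$. The framed grafts are parametrized by $\Lambda_x=G\times_H\cF_x$. Consider observables at $x$ along loops of two kinds: loops independent of $\ep$, and loops of fixed shape and size $\ep$. On grafts they converge to the observables of the limiting configuration on $S^4\vee X$. By compactness, finitely many of these limits embed $\Lambda_x$ equivariantly in a vector space. A partition of unity makes the embedding continuous in $x$.

Composing with an equivariant tubular retraction, we get a map $R$ to $\Lambda_x$, defined on a uniform $\|\cdot\|_1$-neighbourhood of the grafts. It is invariant under based gauge transformations, and has uniformly bounded derivatives by \eqref{path}. On the reducible part of $\Lambda_x$ the holonomy $z$ is a submersion, and we choose the retraction to preserve it there.

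The Dirac operator of $I$ is injective. Its cokernel is spanned, in radial gauge, by a positive function times a constant spinor $e$. In (M), the point $R(c)$ determines $\pm e\in S_x^-\otimes E_x$. Extend $e$ by radial parallel transport for $A$, and multiply by a bump function of scale $\ep$. This spans the line $\Theta$.

\emph{Step 2. The linear estimate.} We fix the gauge with the operator $d_A^\dagger=\varrho^2d_A^{*_{\hat g}}\varrho^{-2}$. Up to a positive factor, this is the adjoint of $d_A$ for the metric $\varrho^{-4}g$. The inner limit of that metric is, after scaling, the round $S^4$. Its outer limit is an asymptotically flat metric on $X\setminus\{x\}$.

On $S^4$, the Laplacian of $I$ is injective on adjoint sections which vanish at the centre, and their image has codimension $\dim G$. Choose an $H$-invariant complement $W$, consisting of sections supported away from infinity. For $c=\text{graft}+v$ and $v=(a,\phi)$, consider the system
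\begin{equation}\label{sys}
d_A^\dagger a\in W,\qquad\text{the equations hold modulo }\Theta,\qquad m_{x,\ep}(c)=0,\qquad R(c)=[1,\alpha].
\end{equation}
Here $\Theta=0$ for instantons, and the components in $W$ and $\Theta$ count as unknowns.

We apply Lemma \ref{patch} to its linearization. The operators $P$ and $D^+$ on $\R^4\setminus\{0\}$ have no homogeneous solutions of degree in $(-3,0)$, and our norms correspond to the degrees $-1\pm\delta$. So the neck model is invertible, and the weights do not change the cohomology of the inner and outer models.

On the outer model the Laplacian is invertible on decaying sections. So $\ker d^\dagger$ is a slice for the gauge group based at $x$. By Proposition \ref{zero}, the outer operator is onto with kernel $T_\alpha\cF_x$, whatever the stabilizer of $\alpha$. The inner operator, extended by $W$ and $\Theta$, is onto with kernel $\mathfrak g/\mathfrak h\oplus\R^5$. The derivative of $(R,m_{x,\ep})$ is an isomorphism on the total kernel $T\Lambda_x\oplus\R^5$. The nonlocal terms satisfy the hypothesis of Lemma \ref{patch}(3), by \eqref{path} and dominated convergence. So the linearization is uniformly invertible.

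\emph{Step 3. Existence and uniqueness.} By the contraction principle, \eqref{sys} has a unique solution in a ball of fixed radius, and its norm is $o(1)$. This is $c(x,\alpha)$. Uniqueness gives equivariance, and with Step 2 the last sentence of the theorem.

It remains to see that the gauge condition can be imposed on a ball of fixed radius. If $\xi(x)=0$, then $\sup|\xi|\le C\|d_A\xi\|_1$ by \eqref{path}. At $c(x,\alpha)$, the infinitesimal action of $\xi$ preserves the last three conditions of \eqref{sys}. So Step 2 gives
$$\|d_A\xi\|_1+|\eta|\le C\|d_A^\dagger d_A\xi+\eta\|_0\qquad(\eta\in W).$$
The operator on the right has index zero, hence is uniformly invertible. The implicit function theorem gives the required based gauge transformations.

Thus, near the grafts, $R$ is a diffeomorphism from the framed solutions of the two middle conditions onto $\Lambda_x$. By Lemma \ref{decay}, these include all true solutions of scale $\ep$.
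\end{proof}

From now on we discard the solutions of scale less than $\ep$. What remains is compact, by Lemma \ref{decay}. We call the solutions of scale $\ep$ its \emph{boundary}.

\section{Orientations}\label{orient}

The determinant lines of the instanton equations are orientable \cite{D2,K}. In charge zero we orient them at the trivial connection, using $\theta$. In charge one we orient them by addition of an instanton, that is, by Lemma \ref{patch}(2). Complex operators get their complex orientations.

The boundary orientation is then the product of those of $X$, of $\cF_x$ and of the instanton on $\R^4$, up to a universal sign. The spaces of connections compatible with a given splitting are connected, so the orientations induced on non-free solutions can be compared at the trivial connection. They therefore agree, up to universal signs, with the usual orientations of $\cR$ and $\M(X,g,\beta)$. Likewise the map $z$ on the circles of Proposition \ref{zero} has total degree $\pm4\lfo(X)$, with a universal sign.

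\chapter{Two cobordisms}\label{ch:cob}

We now cut down the moduli spaces and prove \eqref{one} and \eqref{two}.

\section{The manifold $N$}

Let $\gamma$ be an embedded loop which crosses $Y$ once, positively, at $x_0$. Let $U$ be a thin collar of $Y$, choose a base point $*\in\gamma\setminus\bar U$, and write $E_*$ for the fibre there. Consider
$$f(A)=\mathrm{CS}(A|_Y)\in\R/\Z,\qquad\Phi(A)=\mathrm{hol}_\gamma(A)\in SU(E_*).$$
We shall impose $f=0$ and $\Phi=1$, after simplifying these maps on the boundary by homotopies. The straight path from $c(x,\alpha)$ to the graft lets us work with grafts.

The Chern--Simons invariant of $\alpha|_Y$ is locally constant on the solutions of charge zero, since flat line bundles on $X$ are trivial on $Y$. It changes by one when the bubble crosses $Y$. So $f$ is homotopic on the boundary to $\pm\tau(x)$, and we replace it by this map. The condition $f=0$ then says that the centre is a point $y\in Y$.

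Up to a small error, the holonomy of a graft is the product of the holonomy $\mathsf h$ of $\alpha$ and a contribution from the bubble. The holonomies of $I$ along parallel lines define a map $\R^3\cup\{\infty\}\to SU(2)$ of degree $\pm1$. So $\Phi$ is homotopic to
\begin{equation}\label{Phi}
\Phi=\iota\,k(y)\,\iota^{-1}\,\mathsf h .
\end{equation}
Here $k:Y\to SU(2)\subset G$ equals $1$ outside a small ball around $x_0$, and maps this ball diffeomorphically onto $SU(2)\setminus\{1\}$, with $k(x_0)=-1$. The frame is transported forward along $\gamma$ to $*$.

On the abelian flat connections we keep $\mathsf h$. On the other components we deform it, equivariantly and without changing $z$, to
$$\mathsf h=\begin{cases}-1&\text{on $\cR$ and on $\M(X,g,\beta)$},\\ \diag(-1,-z,z^{-1})&\text{on the circles for }({\rm I}_3),\\ e^{2\pi i/3}&\text{at the free points for }({\rm I}_3).\end{cases}$$
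In the second case this is possible because two sections of an $S^3$-bundle over a circle are homotopic, also relative to a finite set. Extend these homotopies equivariantly into the interior, first for $({\rm I}_2)$ and then for the other two problems, and smooth the result. On a sum $E'\oplus L$, the last diagonal entry of $\Phi$ remains the holonomy of $L$.

Let $N$ be the space of solutions of $({\rm I}_2)$ with $f=0$ and $\Phi=1$. It is also the non-free part of the cut-down spaces for $({\rm I}_3)$ and (M), since a bundle of charge one is not a sum of line bundles.

\begin{lemma}\label{bdry}
The boundaries of the cut-down spaces are as follows.
\begin{enumerate}
\item $\partial N=Y\sqcup(\cR\times SO(3))$, and it is cut out transversely. The point $y\in Y$ is a bubble at $y$ on the abelian flat connection with holonomy $k(y)^{-1}$. The other points are bubbles at $x_0$ on the connections in $\cR$.
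\item For $({\rm I}_3)$, the boundary is cut out transversely. It consists of $\partial N$ and one 2-sphere of free solutions for each point of the circles with $z=-1$.
\item For {\rm(M)}, modulo the circle, the boundary consists of $\partial N$ and, for each point of $\M(X,g,\beta)$, the zero set of a section of a universal line bundle over $S^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We solve $\Phi=1$ in \eqref{Phi}. On the abelian component $\iota^{-1}\mathsf h\iota$ is a coordinate on $\cF_x=G$. So there is exactly one solution for each $y$. It is transverse and lies in $SU(2)$.

If $\mathsf h=-1\in SU(2)$, the equation says $y=x_0$, and the frame is arbitrary in $SO(3)$. Over a Seiberg--Witten solution we divide the frames by its stabilizer to get $S^2$, and the line bundle is given by $\Theta$.

For $G=SU(3)$, a solution requires $\mathsf h$ to have the eigenvalue $1$. This excludes the free points, and on the circles it forces $z=\pm1$. In both cases $\mathsf h$ has eigenvalues $-1,-1,1$. The equation says that $y=x_0$ and that $\iota$ maps the third axis to the fixed line of $\mathsf h$. Varying $y$, that line, and $z$ gives $3+4+1$ independent directions, which proves transversality. For $z=1$ the fixed line is the fibre of $L$, and we recover $\cR\times SO(3)$. For $z=-1$ it lies in the fibre of $E'$. The frames then form a copy of $U(2)$. The group $H$ and the stabilizer of $\alpha$ generate a maximal torus in it, so the quotient is $S^2$.
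\end{proof}

Add a small generic finite rank perturbation, supported in the interior, to the cut-down $SU(2)$ equations. Then $N$ is a compact 4-manifold. We orient it so that $Y$ is a positive boundary component; this differs from the orientation of Section \ref{orient} by a universal sign. Extend the perturbation to the other two problems, using slices, so that their non-free part is still $N$. Here and below we restrict to a small neighbourhood of the solution set, on which the Fredholm map is proper, so that small perturbations preserve compactness.

\section{The two Chern numbers}

\begin{de}
Let $K$ be a compact oriented 4-manifold. For a family $T$ of complex Fredholm operators of index $-1$ which is injective over $\partial K$, put
$$n_D(K)=\langle c_2(-\Ind T),[K,\partial K]\rangle .$$
Suppose instead that $T$ has index $2$ and is surjective over $\partial K$, and that its kernel there is identified with a rank two bundle $E_*$ defined on $K$. Put
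$$n_P(K)=\langle\ch_2(\Ind T-E_*),[K,\partial K]\rangle .$$
\end{de}

Both numbers are additive under gluing. Generically, $n_D$ counts the points with nonzero kernel. All our index bundles come from quaternionic bundles and have $c_1=0$ rationally. So $n_D=\langle\ch_2(\Ind T),[K]\rangle$ when $K$ is closed.

On $N$ we use the two normal operators. Up to compact terms they are $D_A$ and $P_A$, coupled to the rank two bundle $E$. By Lemma \ref{bdry}, the normal derivative $d\Phi$ identifies the kernel of the second with $E_*$ over $\partial N$.

\section{Removing the fixed points}

The next construction is the blow-up of reducibles used in \cite{KM}.

\begin{lemma}\label{blow}
For $({\rm I}_3)$ and {\rm(M)}, let $T$ be the normal operator along $N$ of the cut-down equations. After a small equivariant perturbation, the space of free solutions modulo all symmetries compactifies to an oriented manifold. Its boundary is the free part of the original boundary, together with
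$$S=\{(b,\ell):b\in N,\ \ell\text{ a complex line in }\ker T_b\}.$$
\end{lemma}
\begin{proof}
Perturb $T$ by complex finite rank operators so that $S$ is cut out transversely. It does not meet $\partial N$. In a slice, write a configuration as $(b,tv)$, with $b$ fixed by the circle, $v$ a unit normal vector and $t\ge0$. Divide the normal component of the equations by $t$. The result extends smoothly to $t=0$, where its zero set modulo the circle is $S$ and is transverse. So the free solutions near $N$ form a collar $S\times(0,t_0)$. The remaining free solutions form a compact set, which we make regular. The orientation of $S$ is induced, up to a universal sign, by that of $N$ and the complex structure.
\end{proof}

\begin{prop}\label{rel}
Identities \eqref{one} and \eqref{two} hold.
\end{prop}
\begin{proof}
For (M), Lemma \ref{blow} gives a compact manifold of dimension $6-4-1=1$. The signed count of $S$ is $\pm n_D(N)$. By Lemma \ref{bdry}(3) and Section \ref{orient}, each Seiberg--Witten solution contributes its sign times a universal Euler number to the boundary. This proves \eqref{one}.

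For $({\rm I}_3)$ the dimension is $12-1-8=3$, and $T=(P_A,d\Phi)$ has index zero. Thus $S$ is a closed surface. Represent $T$ by a map of finite rank bundles $F_0\to F_1$. Then $S$ is the zero set of a section of $\ell^*\otimes F_1$ over $\mathbb P(F_0)$, so
$$\langle c_1(\ell^*),[S]\rangle=\langle c_2(F_1-F_0),[N,\partial N]\rangle=n_P(N).$$

Let $\E_n$ be the universal $SU(n)$ bundle. The degree two class $c_3(\E_3)/[X]$ is defined on the whole 3-manifold. Over $S\times X$ we have, rationally, $\E_3=(\E_2\otimes\mathcal L)\oplus\mathcal L^{-2}$ with $\mathcal L^3=\ell^*$. So the class restricts to $-2c_1(\mathcal L)$, and its value on $S$ is $-\frac23n_P(N)$.

On a boundary sphere, the bundle is obtained by attaching a bubble with varying frame to a topologically trivial sum $E'\oplus L$. The value of the class on it is therefore universal. The signed number of spheres is the degree of $z$, which is $\pm4\lfo(X)$. The total value on the boundary is zero, and this proves \eqref{two}.
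\end{proof}

\chapter{The index identity}\label{ch:ind}

In this chapter we prove \eqref{three}. We cap off the boundary components of $N$, compute the two numbers on the caps, and apply the families index theorem to the resulting closed family. A cap may bound only a positive multiple of a component. We then divide all its numbers by that multiple.

\section{The boundary families}

Consider a graft, and suppose that the outer operators of types $D$ and $P$ are invertible. Define adjoints with the metric $g$. The inner model is now Euclidean $\R^4$. There $D_I$ is injective, and $P_I$ is onto with kernel
$$\{d_I\xi:\ d_I^*d_I\xi=0,\ \xi\to\xi_\infty\in\C^2\}.$$
By Lemma \ref{patch}, $D$ is injective on the graft and $P$ is onto. Pairing with the cut-off inner kernel identifies $\ker P$ with $\C^2$, and then, through $\iota$ and parallel transport, with $E_*$. We call this the \emph{local identification}. Fix a small $s_0>0$ as in Chapter \ref{ch:per}.

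\begin{lemma}\label{norm}
Make the following replacements over $\partial N$: the solutions by the grafts, $P$ by $P^{s_0}$ on the component $Y$, and $d\Phi$ by the local identification. Then $n_D(N)$ is unchanged, and $n_P(N)$ changes by $C\lfo(X)+C'$ with $C,C'$ universal.
\end{lemma}
\begin{proof}
At a boundary solution, the normal deformation complex $\Omega^0(E)\to\Omega^1(E)\to\Omega^+(E)$ has cohomology only in degree one. This cohomology is the kernel of $P$ for any choice of adjoint. Step 2 of Theorem \ref{glue} identifies it with the based cohomology $H^1(X,x;\alpha)$ of the outer complex, which is the normal space to the reducibles in $\cF_x$.

Over $Y$ the solutions are exactly ASD, since $\chi=0$ there. So we still have a complex after twisting by $-s\,d\tau$, for $0\le s\le s_0$, and Step 2 still identifies its cohomology with $H^1(X,x;\alpha_s)$. Evaluation on a loop which generates $H_1(X;\Z)$ identifies this group with $\C^2$ for all $s$.

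The unbased outer complex is exact over $Y$ when $s=s_0$, and over $\cR\times SO(3)$ when $s=0$. So the local identification is defined there. Take the kernel element whose inner limit is $d_I\xi$, and subtract $d_A$ of an extension of $\xi$. This shows that its class in $H^1(X,x)$ is minus the coboundary of $\xi_\infty$, up to $o(1)$.

Over $Y$, this coboundary is $e^{\pm s_0}k(y)^{-1}-1$, and $d\Phi$ is read from \eqref{Phi}. So the two identifications differ by the composite of $k$ with a universal homotopy class $SU(2)\to GL_2(\C)$. Over each $SO(3)$ the coboundary is the variation of the frame, and they differ by a universal map, again by \eqref{Phi}. Changing the identification changes $n_P$ by the degree of such a map. Finally, Lemma \ref{patch} applies along the straight paths from the solutions to the grafts.
\end{proof}

\begin{lemma}\label{so3}
Each $SO(3)$ component has a cap, consisting of connections which agree with $\alpha$ outside a small ball, on which $n_D$ and $n_P$ are universal.
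\end{lemma}
\begin{proof}
The framed charge one connections on $\R^4$ which are trivial near infinity form, modulo gauge, a component of $\Omega^3S^3$. This space is rationally acyclic. Fix in it a cap for the $SO(3)$-orbit of $I$, cut off at a large fixed radius. Insert this family at $x_0$ at scale $\ep$, and join it to the grafts by moving the cut-off. The loops of the perturbation miss $x_0$, so the outer operators are constant. They are invertible by Proposition \ref{zero}. By Lemma \ref{patch}, the two numbers equal those of the fixed family on $\R^4$.
\end{proof}

\section{A cap on the infinite cyclic cover}

The family over $Y$ is a product outside $U$. Inside $U$, as $\tau$ increases, the bundle is first reglued by the constant $k(y)^{-1}$ along a parallel copy of $Y$, and then has a bubble at $y$. We can place this family in one lift of $U$ to $\tX$. It becomes a family of connections which are trivialized outside a compact set.

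The space of such connections has the homotopy type of the compactly supported maps $\tX\to BSU(2)$. Rationally $BSU(2)$ is a $K(\Q,4)$, and $H^j_c(\tX)$ is nonzero only for $j=1,4$. So each component is rationally a 3-sphere, detected by the holonomy from end to end. On our family this holonomy is homotopic to $k\cdot k^{-1}$. Hence there is a cap $N'$, with $\partial N'=-Y$, carrying a family $\E'$ on $\tX$ which is trivialized outside a compact set.

Define $n_D(N')$ and $n_P(N')$ by the operators $D$ and $P^{s_0}$ on $\tX$, with $E_*=\C^2$ and the local identification.

\begin{prop}\label{cap}
$n_P(N')-4n_D(N')=4w(X,g,\beta)$.
\end{prop}
\begin{proof}
Translate the family by a large integer $j$ and regard it as a family on $Q$. On $Q$ the constant regluing can be gauged away. So the boundary family extends over $V_j=V\cup\{0\le\tau\le j\}$: to the point $y\in V_j$ we assign a bubble at $y$ on the trivial connection. We obtain a family $\E$ over the closed cycle $B'=V_j\cup N'$, trivialized near the end of $Q$.

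The class $u=c_2(\E)$ lies in $H^*(B')\otimes H^*_c(Q)$. For a surface $\Sigma$ in a fixed compact part of $Q$, the slant product $u/[\Sigma]$ is dual to $\Sigma\subset V_j$. Lemma \ref{indQ} therefore gives $\int u^2=b_2(Q)$. We have $\ch(\E)=2-u+u^2/12$, and the index densities of $D$ and $P$ have leading terms $1$ and $-2$. By excision and the families index theorem,
\begin{equation}\label{closedQ}
\langle\ch_2\Ind D,[B']\rangle=\tfrac1{12}b_2(Q),\qquad\langle\ch_2\Ind P^{s_0},[B']\rangle=-\tfrac16b_2(Q).
\end{equation}

Over a fixed compact part of $Q$, the family is flat except for the bubble. Let $E_-\to B'$ be the bundle of parallel sections of this flat background. For $q\in V$, the value of $u$ on $B'\times\{q\}$ is $c_2(E_-)+1$, since the bubble passes through $q$ once. This value is zero, because $q$ can be moved to the end. So $\langle\ch_2(E_-),[B']\rangle=1$.

Let $T$ be $D$ or $P^{s_0}$. Make the untwisted $T$ on $Q$ invertible by adding finite dimensional spaces to its source and target, with compactly supported maps. Tensor these extra terms with $E_-$, cutting them off near the bubble, and add them to the family. The new family has index class
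$$\Ind T-\ind(T;Q)\,E_- .$$
Over $V_j$ its outer operators are invertible. So it is injective, respectively onto with the local identification. By Lemma \ref{patch} this holds for all small $\ep$, independently of $j$. Over $N'$, as $j\to\infty$, its two models are an invertible operator on $Q$ and the given family on $\tX$. Its $\ch_2$ on $B'$ is therefore $n_D(N')$, respectively $n_P(N')$. By \eqref{closedQ} and Lemma \ref{indQ},
$$n_D(N')=\tfrac1{12}b_2(Q)-\ind(D;Q),\qquad n_P(N')=-\tfrac16b_2(Q)+b^+(Q).$$
Hence $n_P(N')-4n_D(N')=4\ind(D;Q)+b^+(Q)-\frac12b_2(Q)=4\ind(D;Q)+\frac12\sign V$.
\end{proof}

To bring this cap back to $X$, we need to know how it meets its translates. Let $t$ generate the deck group. Choose a connection on $\E'\to N'\times\tX$ which is trivial outside a compact set and, over $\partial N'$, outside $U$. Let $u$ now denote its second Chern form.

\begin{lemma}\label{link}
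For $j\ge1$ one has $\int_{N'\times\tX}u\wedge t^j_*u=0$.
\end{lemma}
\begin{proof}
The class of $u$ on the boundary, in $H^*(Y)\otimes H^*_c(U)$, is the sum of the dual of the diagonal and the class of the regluing. The latter cancels the component of bidegree $(3,1)$. So the class is
$$1\otimes\eta_0+\sum_i\pm a_i\otimes\eta_i .$$
Here the $a_i$ form a basis of $H^1(Y)\oplus H^2(Y)$, and the $\eta_i$ are Poincar\'e dual in $U$ to the dual basis of homology. Write $\eta_i=d\zeta_i$, with $\zeta_i$ compactly supported in $\tX$.

By Stokes, the integral does not change if we add to $u$ the differential of a compactly supported form whose boundary values are supported in $Y\times U$. Nor does it change if we add a closed form with class in $H^3(N',\partial N')\otimes H^1_c(\tX)$, because $H^3_c(\tX)=0$. By the K\"unneth formula we may therefore take $u=\eta_0+\sum\pm d(\tilde a_i\wedge\zeta_i)$, where $\tilde a_i$ extends $a_i$. The integral becomes
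$$\sum_{i,l}\pm\int_Ya_i\wedge a_l\int_{\tX}\zeta_i\wedge t^j_*\eta_l=\pm\operatorname{tr}(\nu_j|H_1(Y))\pm\operatorname{tr}(\nu_j|H_2(Y)).$$
The map $\nu_j$ is defined as follows: fill a cycle of $Y$ by a compact chain in $\tX$, intersect the chain with $t^jY$, and translate back. This is well defined, since $H_2(\tX)=0$ and $H_3(\tX)$ is generated by $Y$.

The part of the chain beyond $tY$ fills its intersection with $tY$, so $\nu_j=\nu_1^j$. By compactness, $\nu_j=0$ for large $j$. Hence $\nu_1$ is nilpotent and all the traces vanish.
\end{proof}

\section{Closing the family}

\begin{prop}\label{index}
Identity \eqref{three} holds.
\end{prop}
\begin{proof}
Take a large odd integer $l$, and regard $\E'$ as a family on the $l$-fold cyclic cover of $X$. By Lemmas \ref{inv} and \ref{patch}, its two numbers do not change. Push it forward to a family of quaternionic bundles of complex rank $2l$ on $X$. The twisted operators remain the same.

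Over $\partial N'$, the direct image is the boundary family of $N$ plus a trivial bundle, with one further regluing, by a cyclic permutation of the $l$ summands. Place this regluing along a parallel copy of $Y$ which misses $\bar U$ and $*$. Deform the permutation to the identity in $SO(l)$, after shrinking the bubble further if necessary. The backgrounds remain sums of flat unitary line bundles. So the outer operators remain invertible, and the deformation contributes to neither number.

Add a trivial bundle of rank $2l-2$ over $N$ and over the caps of Lemma \ref{so3}. The pieces now fit together to give a quaternionic bundle $\F$ over $B\times X$, where $B$ is a closed rational 4-cycle. We evaluate three characteristic numbers.

\emph{(a)} $\langle c_2(\F),[B\times *]\rangle=\langle c_2(E_*),[B]\rangle=:\kappa$. The difference of the two sides is a sum of integrals of $u$ over $N'\times\{q\}$, where $q$ is a lift of $*$. Each of them vanishes, because $q$ can be moved to an end of $\tX$ without crossing the chosen lift of $U$.

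\emph{(b)} $\int_{B\times X}c_2(\F)^2=2\kappa$. Since $H^2(X)=0$, it suffices by K\"unneth to show that the degree one class $c_2(\F)/[Y]$ vanishes. It vanishes on $N$, where $f=0$. It vanishes on $N'$, since $Y$ can be translated off the support of $u$. It vanishes on the other caps, since $Y$ can be moved off a ball. Each cap is attached along a single connected component of $\partial N$, so the class vanishes on their union.

\emph{(c)} $\int_{B\times X}c_4(\F)=0$. The fourth Chern form vanishes wherever $\F$ is the sum of a rank two bundle and a flat one. It also vanishes on the deformation of the permutation, where the curvature involves only two directions. Over $N'$ the bundle is locally the sum of the translates of $\E'$, and the integral is $\sum_{j\ge1}\int u\wedge t^j_*u$. This is zero by Lemma \ref{link}.

Thus $\int\ch_4(\F)=\frac1{12}\int(c_2^2-2c_4)=\kappa/6$. The Euler and Pontryagin classes of $X$ vanish, so the families index theorem gives
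$$n_D(B)=\frac\kappa6,\qquad n_P(B)=-\frac\kappa3+\kappa=\frac{2\kappa}3 .$$
Therefore $n_P(B)-4n_D(B)=0$. The cap $N'$ contributes $4w$ to this quantity, by Proposition \ref{cap}. The other caps contribute a universal multiple of $\#\cR=4\lfo(X)$, by Lemma \ref{so3}. Together with Lemma \ref{norm}, this proves \eqref{three}.
\end{proof}

\chapter{The comparison theorem}\label{ch:end}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{rel} and \ref{index}, there are universal constants $a,b,c$ such that
$$w(X,g,\beta)=a\,\#\M(X,g,\beta)+b\,\lfo(X)+c$$
for every $X$ and every regular pair.

Take $S^1\times S^3$ with the standard metric and $\beta=0$. The three quantities $w$, $\#\M$ and $\lfo$ vanish. Hence $c=0$, and $\lsw(S^1\times S^3)=0$.

Take $S^1\times\Sigma(2,3,5)$ with a product metric of positive scalar curvature and $\beta=0$. There are no monopoles, so $w=-\lsw$. By the known product case \cite{Lim,MRS}, this equals $\lfo=\pm1$. Hence $b=1$.

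Return to $S^1\times S^3$, and let $\beta$ be a large generic imaginary multiple of the standard contact form of $S^3$. Then $w$ is, up to sign, the spectral flow of the Dirac operator of $S^3$ along the segment from $0$ to $\beta$. This is nonzero, since it grows quadratically \cite{T2}. A small further perturbation makes the pair regular without changing $w$. As $\lsw=0$, we have $\#\M=w\ne0$. Hence $a=1$.

So $\#\M(X,g,\beta)-w(X,g,\beta)=-\lfo(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first statement follows from $\lsw\equiv\rho\pmod2$ \cite{MRS}. In the second, $\lfo(X)=0$ by definition. Under the hypotheses of the third, $\lsw(X)=-h(Y)$ by Lin's theorem \cite{Lin}.
\end{proof}

\appendix
\chapter{A patching lemma}

The following is the usual excision argument, as in \cite[\S7.1]{DK}.

Let $T_i:L^p_1\to L^p$ be first order elliptic operators on complete manifolds $M_i$, with uniformly bounded geometry and coefficients. Weights are absorbed by conjugation. Suppose that $M_i$ is covered by a fixed number of regions, whose overlaps have widths tending to infinity. Suppose that on the $j$-th region, $T_i$ differs by $o(1)$ in operator norm from a Fredholm operator $T^{(j)}$ on a model manifold, and that these regions exhaust the models. The models may vary in compact families.

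\begin{lemma}\label{patch}
For large $i$ the following holds.
\begin{enumerate}
\item If the models are invertible, the $T_i$ are uniformly invertible. This remains true when finite dimensional spaces are added to source and target, with compactly supported maps.
\item For compact families, $\Ind T_i=\sum_j\Ind T^{(j)}$. This also holds relative to a subspace over which the models are invertible after such additions.
\item Let $K_i$ be uniformly bounded compact terms, possibly involving added finite dimensional spaces. Suppose that, if $v_i$ is bounded and converges weakly on each model, then $K_iv_i$ converges in norm to the value of a fixed compact operator $K$ on the limits. If $\bigoplus T^{(j)}+K$ is invertible, then $T_i+K_i$ is uniformly invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose cut-off functions subordinate to the regions, with $\sum\chi_j^2=1$ and $\|d\chi_j\|_{C^1}=o(1)$. Then $\sum\chi_j(T^{(j)})^{-1}\chi_j$ is a bounded two-sided inverse up to $o(1)$. This proves 1.

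For 2, make the model families onto by adding trivial bundles to the source. Then make them invertible by adding their kernel bundles to the target. The added maps can be approximated by compactly supported ones. Apply 1, which also holds along homotopies of these choices.

For 3, the same stabilization gives $\|v\|\le C\|T_iv\|+C\|v\|_{L^p(Z)}$, where $Z$ is a fixed compact subset of the models. Suppose $\|v_i\|=1$ and $(T_i+K_i)v_i\to0$. A weak limit on the models solves the limiting system, so it is zero. Then $K_iv_i\to0$ and $\|v_i\|_{L^p(Z)}\to0$ along a subsequence, a contradiction. So $T_i+K_i$ is uniformly bounded below. Its index is zero by 2.
\end{proof}

For a graft, the regions are $\{r\le\ep^{3/5}\}$, $\{\ep^{7/10}\le r\le\ep^{3/10}\}$ and $\{r\ge\ep^{2/5}\}$. The middle model is an invertible translation invariant operator on $\R\times S^3$, conjugated by $(\cosh t)^{-\delta}$. It is invertible for small $\delta$.

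\begin{thebibliography}{LRS2}
\bibitem[AHS]{AHS} M. Atiyah, N. Hitchin, I. Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London A 362 (1978).
\bibitem[AS]{AS} M. Atiyah, I. Singer, \emph{The index of elliptic operators IV}, Ann. of Math. 93 (1971).
\bibitem[D1]{D1} S. Donaldson, \emph{An application of gauge theory to four dimensional topology}, J. Differential Geom. 18 (1983).
\bibitem[D2]{D2} S. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).
\bibitem[DK]{DK} S. Donaldson, P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford, 1990.
\bibitem[FL1]{FL1} P. Feehan, T. Leness, \emph{$PU(2)$ monopoles I: regularity, Uhlenbeck compactness, and transversality}, J. Differential Geom. 49 (1998).
\bibitem[FL2]{FL2} P. Feehan, T. Leness, \emph{$SO(3)$ monopoles, level-one Seiberg--Witten moduli spaces, and Witten's conjecture in low degrees}, Topology Appl. 124 (2002).
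\bibitem[FO]{FO} M. Furuta, H. Ohta, \emph{Differentiable structures on punctured 4-manifolds}, Topology Appl. 51 (1993).
\bibitem[KT]{KT} H. Konno, M. Taniguchi, \emph{Positive scalar curvature and 10/8-type inequalities on 4-manifolds with periodic ends}, Invent. Math. 222 (2020).
\bibitem[K]{K} P. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).
\bibitem[KM]{KM} P. Kronheimer, T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge, 2007.
\bibitem[Lim]{Lim} Y. Lim, \emph{The equivalence of Seiberg--Witten and Casson invariants for homology 3-spheres}, Math. Res. Lett. 6 (1999).
\bibitem[Lin]{Lin} J. Lin, \emph{The Seiberg--Witten equations on end-periodic manifolds and an obstruction to positive scalar curvature metrics}, J. Topol. 12 (2019).
\bibitem[LRS1]{LRS1} J. Lin, D. Ruberman, N. Saveliev, \emph{A splitting theorem for the Seiberg--Witten invariant of a homology $S^1\times S^3$}, Geom. Topol. 22 (2018).
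\bibitem[LRS2]{LRS2} J. Lin, D. Ruberman, N. Saveliev, \emph{On the monopole Lefschetz number of finite order diffeomorphisms}, Geom. Topol. 25 (2021).
\bibitem[Ma]{Ma} L. Ma, \emph{A surgery formula for the Casson--Seiberg--Witten invariant of integral homology $S^1\times S^3$}, J. Topol. 14 (2021).
\bibitem[MRS]{MRS} T. Mrowka, D. Ruberman, N. Saveliev, \emph{Seiberg--Witten equations, end-periodic Dirac operators, and a lift of Rohlin's invariant}, J. Differential Geom. 88 (2011); arXiv:0905.4319.
\bibitem[OT]{OT} C. Okonek, A. Teleman, \emph{Quaternionic monopoles}, Comm. Math. Phys. 180 (1996).
\bibitem[PT]{PT} V. Pidstrigach, A. Tyurin, \emph{Localisation of Donaldson invariants along the Seiberg--Witten classes}, arXiv:dg-ga/9507004.
\bibitem[RS]{RS} D. Ruberman, N. Saveliev, \emph{Casson-type invariants in dimension four}, arXiv:math/0501090.
\bibitem[T0]{T0} C. Taubes, \emph{Self-dual Yang--Mills connections on non-self-dual 4-manifolds}, J. Differential Geom. 17 (1982).
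\bibitem[T1]{T1} C. Taubes, \emph{Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. 25 (1987).
\bibitem[T2]{T2} C. Taubes, \emph{Asymptotic spectral flow for Dirac operators}, Comm. Anal. Geom. 15 (2007).
\bibitem[V]{V} D. Veloso, \emph{Seiberg--Witten theory on 4-manifolds with periodic ends}, thesis, Aix-Marseille Universit\'e, 2014; arXiv:1807.11930.
\end{thebibliography}
\end{document}
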